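\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{example}[thm]{Example}

\newcommand{\bR}{\mathbb R}
\newcommand{\bC}{\mathbb C}
\newcommand{\bP}{\mathbb P}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bF}{\mathbb F}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cO}{\mathcal O}
\newcommand{\veps}{\varepsilon}
\newcommand{\bfd}{\mathbf d}

\begin{document}

\title{Asymptotically maximal complete intersections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Smith--Thom inequality bounds the total mod $2$ Betti number of the real locus of an
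algebraic variety by that of the complex locus. We show that the bound is asymptotically
sharp for hypersurfaces of large degree in every polarized smooth real projective variety
with a real point. The same holds for complete intersections of any codimension, with
different polarizations and independent degrees. In our examples each real Betti number is
asymptotic to the corresponding Hodge number. We also show that the asymptotic lower bounds
for individual Betti numbers of hypersurfaces in a projective space hold in all such
ambient varieties of the same dimension.
\end{abstract}

\maketitle

\section{Introduction}
Let $Z$ be a real projective variety with real locus $\bR Z$ and complex locus $\bC Z$.
The Smith--Thom inequality states that
\begin{equation}\label{eq:ST}
b_*(\bR Z)\le b_*(\bC Z),
\end{equation}
where $b_*$ is the sum of the Betti numbers with coefficients in $\bF_2$ (see \cite{DK00}).
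The variety is called maximal if equality holds. The sharpness of \eqref{eq:ST} in a given
family is a basic question in the topology of real algebraic varieties. Maximal plane curves
of all degrees were constructed by Harnack \cite{Ha76}, and maximal surfaces in $\bP^3$ by
Viro \cite{Vi79}.

Now let $X$ be a smooth geometrically connected real projective variety of dimension $n\ge1$
and let $L$ be an ample real line bundle on $X$. A smooth hypersurface $Z_d\in|L^d|$ satisfies
$b_*(\bC Z_d)=(L^n)d^n+O(d^{n-1})$, where $(L^n)$ is the top self-intersection number.
A sequence of smooth real hypersurfaces $Z_d\in |L^d|$ is called asymptotically maximal if
\[
b_*(\bR Z_d)/b_*(\bC Z_d)\to 1\quad\text{as } d\to\infty .
\]
Such sequences were constructed by Itenberg and Viro in projective spaces \cite{IV07}
(see also \cite{Ar22}) and by Bertrand in toric varieties, where he also treats complete
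intersections \cite{Be06}. For curves on surfaces one can use Harnack's method of small
perturbations, see \cite{GW11}. The constructions in higher dimension rely on patchworking,
and hence on the toric structure. For a general $X$, hypersurfaces close to the bound
\eqref{eq:ST} are known to be very rare \cite{GW11,An24}, but their existence remained open.
The best general results we are aware of are probabilistic. They give hypersurfaces and
complete intersections with $b_*(\bR Z_d)\ge cd^n$ for some constant $c>0$, without reaching
the constant in the upper bound \cite{GW14,GW15,An23}.

We show that the only obstruction is the absence of real points. In the theorems below $X$
is as above and $\bR X\ne\emptyset$.

\begin{thm}\label{thm:hyp}
For any ample real line bundle $L$ on $X$ and all large $d$ there exist smooth real
hypersurfaces $Z_d\in|L^d|$ such that
\[
b_*(\bC Z_d)-b_*(\bR Z_d)=O(d^{n-1}).
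\]
In particular, the sequence $Z_d$ is asymptotically maximal.
\end{thm}

The theorem applies, for instance, to real Grassmannians and flag varieties, to real abelian
varieties, and to varieties of general type with a real point. The variety $X$ itself need
not be maximal.

In higher codimension we allow a different line bundle for each equation and impose no
relation between the degrees. We also determine the asymptotics of each Betti number.

\begin{thm}\label{thm:ci}
Let $L_1,\dots,L_k$, $1\le k\le n$, be ample real line bundles on $X$. There is a constant $C$
with the following property. For all $d_1,\dots,d_k$ with $d=\min_i d_i\ge C$ there exist real
sections $s_i$ of $L_i^{d_i}$ cutting out a smooth variety $Z$ of codimension $k$ such that
\[
b_*(\bR Z)\ge \Bigl(1-\frac Cd\Bigr)b_*(\bC Z)
\]
and, for all $j$,
\[
\bigl|b_j(\bR Z)-h^{j,n-k-j}(\bC Z)\bigr|\le \frac Cd\, b_*(\bC Z).
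\]
\end{thm}

The same conclusion holds for zero loci of sections of $\cE\otimes L^d$, where $\cE$ is a fixed
real vector bundle (Corollary \ref{cor:bundle}). This is the setting of \cite{GW15}.

The largest possible growth of a single Betti number $b_j(\bR Z_d)$ is unknown already for
surfaces in $\bP^3$, see \cite{Bi03,Ar22}. Our last theorem says that, after normalization by
$(L^n)$, this growth is smallest when the ambient variety is the projective space.

\begin{thm}\label{thm:transfer}
Let $L$ be an ample real line bundle on $X$. There are positive integers $\kappa,c,C$ such that
for any smooth real hypersurface $A\subset\bP^n$ of degree $m$ and any $d\ge \kappa m+c$ there
exists a smooth real hypersurface $Z\in|L^d|$ with
\[
b_j(\bR Z)\ge \kappa^n(L^n)\bigl(b_j(\bR A)-Cm^{n-1}\bigr)\quad\text{for all } j .
\]
\end{thm}

Let us describe the method. We measure the topology of a noncompact manifold by the rank of
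its mod $2$ intersection form. The contributions of disjoint open subsets to this rank add up,
and they survive small perturbations of the equations. So it suffices to degenerate the
equations and to examine the limit in several disjoint rescaled charts. For hypersurfaces the
charts are centered at the points of a totally real intersection of $n$ divisors in
$|L^\kappa|$. For complete intersections we let the first equation concentrate along a flag
$X\supset Y_1\supset Y_2\supset\cdots$. Near $Y_a$ the limit is the product of a hypersurface
in $\bR^a$ and a complete intersection in $Y_a$. These products account for all the leading
terms of $b_*(\bC Z)$.

Section \ref{sec:prelim} contains the asymptotics of the Hodge numbers and the properties of
the intersection rank. Section \ref{sec:hyp} deals with hypersurfaces and
Section \ref{sec:ci} with complete intersections. The Appendix treats projective spaces,
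where the result is due to Itenberg and Viro; we include a proof in order to keep the paper
self-contained.

\section{Preliminaries}\label{sec:prelim}
\subsection{Conventions}
Ambient varieties are smooth, projective, geometrically connected, of positive dimension and
defined over $\bR$. Bundles, sections and polynomials are real. Homology is taken with
coefficients in $\bF_2$. Manifolds are smooth, of pure dimension and without boundary, unless
stated otherwise. They may be noncompact or disconnected.

For $A,B\in\bR[t]$ we write $A\succeq B$ if $A-B$ has nonnegative coefficients. We write
$A\succeq B-O(q)$ if all coefficients of $B-A$ are at most $Cq$, with $C$ independent of the
degrees of the equations under consideration. Such estimates can be multiplied. Namely,
suppose that $A_i\succeq0$, $B_i\succeq 0$, $B_i=O(q_i)$ and $A_i\succeq B_i-O(q_i/d)$ for $i=1,2$.
Then
\begin{equation}\label{eq:mult}
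A_1A_2\succeq B_1B_2-O(q_1q_2/d),
\end{equation}
as one sees by replacing $A_i$ with the coefficientwise minimum of $A_i$ and $B_i$.

\subsection{Hodge numbers}
We define polynomials $E_a(t)$, $a\ge1$, by
\[
E(x)=\sum_{a\ge1}E_a(t)x^a=\frac{e^{(1-t)x}-1}{1-te^{(1-t)x}} .
\]
Thus $a!E_a$ is the Eulerian polynomial. One has $E'=(1+E)(1+tE)$, so $E_1=1$ and
\begin{equation}\label{eq:euler}
(N+1)E_{N+1}=(1+t)E_N+t\sum_{a=1}^{N-1}E_aE_{N-a},\qquad N\ge1 .
\end{equation}
In particular, $E_a\succeq0$ and $E_a(1)=1$.

Let $L_1,\dots,L_k$ be ample line bundles on an $n$-dimensional variety $X$, $1\le k\le n$.
For $\bfd=(d_1,\dots,d_k)$ we put $d=\min_i d_i$ and
\begin{align*}
v_n(\bfd)&=\sum d_1^{a_1}\cdots d_k^{a_k},\\
\Theta_X(\bfd)&=\sum d_1^{a_1}\cdots d_k^{a_k}\,(L_1^{a_1}\cdots L_k^{a_k})\,
E_{a_1}(t)\cdots E_{a_k}(t).
\end{align*}
Both sums run over positive integers $a_1,\dots,a_k$ with $a_1+\dots+a_k=n$. The intersection
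numbers $(L_1^{a_1}\cdots L_k^{a_k})$ are positive, so the ratio of $\Theta_X(\bfd)|_{t=1}$ and
$v_n(\bfd)$ stays between two positive constants.

\begin{lem}\label{lem:hodge}
Let $Z\subset X$ be the zero locus of a transverse section of $\cF=\bigoplus_i L_i^{d_i}$. Then
\begin{gather*}
\sum_j h^{j,n-k-j}(\bC Z)\,t^j=\Theta_X(\bfd)+O(v_n(\bfd)/d),\\
b_*(\bC Z)=\Theta_X(\bfd)|_{t=1}+O(v_n(\bfd)/d).
\end{gather*}
The same formulas, with $L_i=L$ and $d_i=d$, hold for $\cF=\cE\otimes L^d$, where $\cE$ is a
fixed bundle of rank $k$ and $d$ is large.
\end{lem}
\begin{proof}
The bundle $\cF$ is ample. By the Lefschetz theorem for ample bundles
\cite[Section 7.1]{La04}, the groups $H^i(\bC X,\bC Z)$ vanish for $i\le n-k$, with
coefficients in $\bC$ or in $\bF_2$. Together with Poincar\'e duality this shows that the
cohomology of $\bC Z$ outside the middle degree has bounded dimension. The
Hirzebruch--Riemann--Roch theorem \cite{Hi66} gives
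\[
\sum_{p,q}(-1)^{p+q}h^{p,q}(\bC Z)\,t^p
=\int_{\bC X}T\cdot\prod_{i=1}^k\frac{e^{(1-t)x_i}-1}{e^{(1-t)x_i}-t}.
\]
Here $x_i$ are the Chern roots of $\cF$, and the class $T\in H^*(\bC X;\bQ)[t]$ depends only on
$X$ and has degree zero component $1$. The $i$-th factor equals $-E(-x_i)$. Hence the right
hand side is a polynomial in $\bfd$ whose part of degree $n$ is $(-1)^{n-k}\Theta_X(\bfd)$.
For $\cF=\bigoplus_i L_i^{d_i}$ every other monomial has degree less than $n$ and is divisible
by $d_1\cdots d_k$, so it is at most $v_n(\bfd)/d$. For $\cF=\cE\otimes L^d$ the other terms are
$O(d^{n-1})$. This proves the first formula. At $t=1$ the left hand side is the Euler
characteristic of $\bC Z$, which gives the second one.
\end{proof}

\subsection{The intersection rank}
\begin{dfn}
For a manifold $M$ of dimension $m$ let $r_j(M)$ be the rank of the intersection pairing
$H_j(M)\times H_{m-j}(M)\to\bF_2$. We put $R(M)=\sum_j r_j(M)t^j$.
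\end{dfn}

All manifolds below are diffeomorphic to open subsets of semialgebraic manifolds. The ranks
are then finite, by the first two parts of the next lemma.

\begin{lem}\label{lem:rank}
\begin{enumerate}
\item One has $r_j(M)\le b_j(M)$, with equality if $M$ is compact.
\item If $M_1,\dots,M_l\subset M$ are disjoint open subsets, then $R(M)\succeq\sum_i R(M_i)$.
\item One has $R(M\times M')=R(M)R(M')$.
\item Let $D\subset M$ be a submanifold of codimension one, closed as a subset. Then the
kernel of the intersection map $H_j(M)\to H_{j-1}(D)$ is the image of $H_j(M\setminus D)$.
In particular,
\[
r_j(M\setminus D)\ge r_j(M)-b_{j-1}(D)-b_{m-j-1}(D).
\]
\end{enumerate}
\end{lem}
\begin{proof}
The first claim follows from Poincar\'e duality and the third from the K\"unneth formula.
The second holds because the map $\bigoplus_i H_*(M_i)\to H_*(M)$ preserves the intersection
pairing. The last claim follows from the exact sequence of the pair $(M,M\setminus D)$ and the
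Thom isomorphism $H_j(M,M\setminus D)\simeq H_{j-1}(D)$.
\end{proof}

For a smooth map $s:U\to\bR^k$ let $V(s)$ be the manifold of those zeros of $s$ at which $s$ is
a submersion. We write $R(s)=R(V(s))$. Multiplying $s$ by an invertible matrix of functions
does not change $V(s)$, so the notation makes sense for sections of vector bundles. Algebraic
sections are always evaluated on real points.

\begin{lem}\label{lem:stable}
For any $s:U\to\bR^k$ as above there is a relatively compact open subset $U'\subset U$ such that
$R(s'|_{U'})\succeq R(s)$ for every smooth map $s'$ which is defined near $\overline{U'}$ and is
sufficiently $C^1$-close to $s$ on $\overline{U'}$.
\end{lem}
\begin{proof}
The ranks $r_j(V(s))$ are attained on finitely many cycles. Choose a compact submanifold with
boundary $K\subset V(s)$ of codimension zero whose interior $K^\circ$ contains these cycles. Then
$R(K^\circ)\succeq R(s)$. Since $s$ is a submersion near $K$, there are a small ball $B\subset\bR^k$
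centered at $0$ and an embedding $K\times \overline B\to U$ which identifies $s$ with the second
projection. Let $U'=K^\circ\times B$. The restriction of $s'$ to each $\{x\}\times \overline B$ is
$C^1$-close to the identity. So it has exactly one zero, which lies in $B$ and is nondegenerate.
Thus $V(s'|_{U'})$ is diffeomorphic to $K^\circ$.
\end{proof}

\begin{cor}\label{cor:smooth}
Let $s$ be a section of a globally generated vector bundle on $X$. Then the same bundle has a
section which is transverse on $\bC X$ and whose zero locus $Z$ satisfies
$\sum_j b_j(\bR Z)t^j\succeq R(s)$.
\end{cor}
\begin{proof}
By Bertini's theorem the transverse sections are dense in the space of real sections.
Choose one close to $s$ and apply Lemmas \ref{lem:stable} and \ref{lem:rank}. The proof of
Lemma \ref{lem:stable} works for sections of a bundle, with $K\times\overline B$ replaced by a
small disc bundle over $K$.
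\end{proof}

\subsection{Polynomials and forms}
A polynomial $P$ in $a$ variables is regarded as a function on $\bR^a$.

\begin{lem}\label{lem:affine}
For any smooth hypersurface $A\subset\bP^a$ of degree $m$ there is a polynomial $P$ in $a$
variables of degree at most $m$ with
\[
R(P)\succeq\sum_j b_j(\bR A)t^j-O(m^{a-1}).
\]
The implied constant depends only on $a$.
\end{lem}
\begin{proof}
Choose a real hyperplane $H$ transverse to $A$, and let $P$ be the equation of $A$ in
$\bP^a\setminus H$. By \eqref{eq:ST} and Lemma \ref{lem:hodge} one has
$b_*(\bR A\cap \bR H)=O(m^{a-1})$. It remains to use parts (1) and (4) of Lemma \ref{lem:rank}.
\end{proof}

The following proposition is a form of the theorem of Itenberg and Viro \cite{IV07}. It is
proved in the Appendix.

\begin{prop}\label{prop:proj}
Fix $a\ge1$. For every $m\ge1$ there is a polynomial $P$ in $a$ variables of degree at most $m$
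such that $R(P)\succeq E_a(t)m^a-O(m^{a-1})$.
\end{prop}

We need to combine such polynomials for different $a$ into a single form. For a homogeneous
polynomial $F(x_0,\dots,x_N)$ and $0\le a\le N$ we put
\[
F^{(a)}(u_0,\dots,u_{a-1})=F(u_0,\dots,u_{a-1},1,0,\dots,0).
\]
In particular, $F^{(0)}$ is a number.

\begin{lem}\label{lem:form}
Suppose that Proposition \ref{prop:proj} holds for all $a\le N$. Then for every $m\ge1$ there is a
form $F(x_0,\dots,x_N)$ of degree $m$ such that $F^{(0)}>0$ and, for $1\le a\le N$, zero is a
regular value of $F^{(a)}$ and
\[
R(F^{(a)})\succeq E_a(t)m^a-O(m^{a-1}).
\]
\end{lem}
\begin{proof}
Let $P_0=1$. For $1\le a\le N$ let $P_a$ be the polynomial of degree at most $m-1$ given by
Proposition \ref{prop:proj} (for $m=1$ take $P_a=1$). Consider the form
\[
F=\sum_{a=0}^N\eta^{N-a}x_a^m\,P_a(x_0/x_a,\dots,x_{a-1}/x_a),\qquad \eta>0 .
\]
The $b$-th summand is divisible by $x_b$, so it does not contribute to $F^{(a)}$ if $b>a$.
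Therefore $\eta^{a-N}F^{(a)}\to P_a$ as $\eta\to0$. By Lemma \ref{lem:stable},
$R(F^{(a)})\succeq R(P_a)$ for small $\eta$. A small generic perturbation of $F$ preserves these
inequalities and the sign of $F^{(0)}$, and makes zero a regular value of all $F^{(a)}$, $a\ge1$.
\end{proof}

\section{Hypersurfaces}\label{sec:hyp}
Throughout this section $X$ has dimension $n$ and $U\subset\bR X$ is a nonempty open subset.

\subsection{Totally real intersections}
We begin with curves. The next lemma is a variant of a result of Scheiderer on divisors
supported on real points \cite{Sc00}. We need the points to be distinct and to lie in a given
open set.

\begin{lem}\label{lem:curve}
Let $Y$ be a smooth geometrically connected projective curve, let $I\subset\bR Y$ be a nonempty
open subset, and let $A$ be a line bundle of positive degree on $Y$. For infinitely many $q$ the
bundle $A^q$ has a section all of whose complex zeros are simple and belong to $I$.
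\end{lem}
\begin{proof}
Let $J$ be the Jacobian of $Y$. Then $\bR J$ is a compact abelian Lie group whose dimension is
the genus $g$ of $Y$. Choose $q_0\ge1$ with $l=q_0\deg A\ge g$ and consider the map
\[
\alpha:I^l\to\bR J,\qquad (x_1,\dots,x_l)\mapsto \cO(x_1+\dots+x_l)\otimes A^{-q_0}.
\]
Its codifferential evaluates regular $1$-forms at $x_1,\dots,x_l$. Since $I$ is infinite and
$l\ge g$, the map $\alpha$ is a submersion on a nonempty open set. Torsion points are dense in
$\bR J$, so there is a point $x\in I^l$ at which $\alpha$ is a submersion and $\alpha(x)$ has
finite order. Let $q_1\ge3$ be any multiple of this order and put
\[
\Sigma:(I^l)^{q_1}\to\bR J,\qquad (x^{(1)},\dots,x^{(q_1)})\mapsto\sum_i\alpha(x^{(i)}).
\]
Then $\Sigma(x,\dots,x)=0$. Given two of the $lq_1$ coordinates, one of the $q_1$ blocks contains
neither of them. Hence $\Sigma$ together with these two coordinates is a submersion at
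$(x,\dots,x)$. It follows that near this point $\Sigma^{-1}(0)$ is a manifold in which each
diagonal has codimension one. A point of $\Sigma^{-1}(0)$ outside the diagonals gives a reduced
divisor $D$ supported in $I$ with $\cO(D)\simeq A^{q_0q_1}$ over $\bC$. Since the map
$\mathrm{Pic}\,Y\to\mathrm{Pic}\,Y_\bC$ is injective, $D$ is the divisor of a real section.
\end{proof}

\begin{lem}\label{lem:flag}
Let $A$ be a very ample line bundle on $X$. There are sections $h_0,\dots,h_n$ of $A$ and a point
$p\in U$ such that $h_n(p)\ne0$ and, for $0\le a\le n$,
\[
Y_a=\{h_0=\dots=h_{a-1}=0\}
\]
is a transverse intersection containing $p$. The varieties $Y_a$ with $a<n$ are geometrically
connected.
\end{lem}
\begin{proof}
The $n$-tuples of sections with a transverse common zero in $U$ form a nonempty open set in the
Euclidean topology. By Bertini's theorem this set contains a tuple for which all $Y_a$ are
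transverse intersections. Let $p\in U$ be a common zero, and let $h_n$ be any section with
$h_n(p)\neq0$. The last claim follows from the Lefschetz theorem.
\end{proof}

\begin{prop}\label{prop:points}
Let $L$ be an ample line bundle on $X$. There exist $\kappa\ge1$, sections $f_0,\dots,f_n$ of
$L^\kappa$, and a set $S\subset U$ of $\kappa^n(L^n)$ points such that $f_0,\dots,f_{n-1}$ have a
transverse common zero at each point of $S$, and $f_n$ has no zeros in $S$.
\end{prop}
\begin{proof}
Apply Lemma \ref{lem:flag} to a very ample power $A=L^{\kappa_0}$. Then apply
Lemma \ref{lem:curve} to the curve $Y=Y_{n-1}$ and the set $I=\bR Y\cap U\cap\{h_n\ne0\}$.
We obtain a section of $A^q|_Y$ with $q(A^n)$ simple zeros in $I$. Taking $q$ large, we extend it
to a section $f_{n-1}$ of $A^q$ on $X$ by Serre vanishing. At each of these zeros the functions
\[
h_0/h_n,\ \dots,\ h_{n-2}/h_n,\ f_{n-1}/h_n^q
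\]
are local coordinates on $\bR X$. We put $f_n=h_n^q$ and
\[
f_i=\prod_{l=1}^q(h_i-l\eta h_n),\qquad 0\le i\le n-2 .
\]
For small $\eta>0$ the sections $f_0,\dots,f_{n-1}$ have $q^{n-1}$ transverse common real zeros near
each of the $q(A^n)$ points. So we can take $\kappa=\kappa_0q$.
\end{proof}

\subsection{Transplanting polynomials}
\begin{prop}\label{prop:transfer}
Let $L$ be an ample line bundle on $X$. There are positive integers $\kappa$ and $c$ such that for
any polynomial $P$ in $n$ variables of degree at most $m$ and any $d\ge\kappa m+c$ there is a section
$s$ of $L^d$ with
\[
R(s|_U)\succeq\kappa^n(L^n)\,R(P).
\]
\end{prop}
\begin{proof}
Take $\kappa$, $f_i$ and $S$ from Proposition \ref{prop:points}. Choose $c$ so that $L^{c'}$ is
globally generated for all $c'\ge c$. Let $g$ be a section of $L^{d-\kappa m}$ with no zeros in $S$,
and put
\[
s=g\,f_n^m\,P\Bigl(\frac{f_0}{\veps f_n},\dots,\frac{f_{n-1}}{\veps f_n}\Bigr),\qquad\veps>0 .
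\]
The points of $S$ have disjoint neighborhoods in $U$ on which $gf_n$ does not vanish and which the
functions $f_i/f_n$, $i<n$, map diffeomorphically onto a fixed ball around the origin. In each
neighborhood $V(s)$ is identified with the intersection of $V(P)$ and a ball whose radius tends to
infinity as $\veps\to0$. For small $\veps$ this ball contains cycles on which the ranks $r_j(V(P))$
are attained. The claim now follows from Lemma \ref{lem:rank}(2).
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:hyp} and \ref{thm:transfer}]
Theorem \ref{thm:transfer} follows by combining Lemma \ref{lem:affine},
Proposition \ref{prop:transfer} and Corollary \ref{cor:smooth}.

To prove Theorem \ref{thm:hyp}, put $m=\lfloor(d-c)/\kappa\rfloor$ and take $P$ from
Proposition \ref{prop:proj}. Proposition \ref{prop:transfer} gives a section $s$ of $L^d$ with
\begin{equation}\label{eq:k=1}
R(s|_U)\succeq (L^n)E_n(t)\,d^n-O(d^{n-1}).
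\end{equation}
Since $E_n(1)=1$, Corollary \ref{cor:smooth} provides a smooth hypersurface $Z_d\in|L^d|$ with
$b_*(\bR Z_d)\ge (L^n)d^n-O(d^{n-1})$. We conclude by Lemma \ref{lem:hodge} and \eqref{eq:ST}.
\end{proof}

Let us put
\[
\beta_j(X,L)=\liminf_{d\to\infty}\ \max_{Z}\ \frac{b_j(\bR Z)}{(L^n)\,d^n},
\]
where $Z$ runs over the smooth real members of $|L^d|$. Applying Theorem \ref{thm:transfer} with
$m=\lfloor(d-c)/\kappa\rfloor$, we obtain the following.

\begin{cor}\label{cor:beta}
If $\bR X\ne\emptyset$, then $\beta_j(X,L)\ge\beta_j(\bP^n,\cO(1))$ for all $j$.
\end{cor}

\begin{rem}
Arnal \cite{Ar22} proved that for $n\ge3$ and $0\le j\le n-1$ the number $\beta_j(\bP^n,\cO(1))$ is
strictly larger than the coefficient of $t^j$ in $E_n$. By Corollary \ref{cor:beta} and
Lemma \ref{lem:hodge}, for the same $n$ and $j$ and all large $d$ the system $|L^d|$ on $X$ contains
smooth hypersurfaces with $b_j(\bR Z)>h^{j,n-1-j}(\bC Z)$.
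\end{rem}

\section{Complete intersections}\label{sec:ci}
The polynomial $\Theta_X(\bfd)$ involves all the mixed intersection numbers
$(L_1^{a_1}\cdots L_k^{a_k})$ with positive exponents. We realize the terms with different values of
$a_1$ in different parts of $\bR X$.

\begin{thm}\label{thm:local}
Let $L_1,\dots,L_k$ be ample line bundles on a variety $X$ of dimension $n\ge k$, and let
$U\subset\bR X$ be a nonempty open subset. If $d=\min_i d_i$ is large enough, then there is a section
$s=(s_1,\dots,s_k)$ of $\bigoplus_iL_i^{d_i}$ such that
\[
R(s|_U)\succeq\Theta_X(\bfd)-O(v_n(\bfd)/d).
\]
\end{thm}
\begin{proof}
We use induction on $k$. The case $k=1$ is \eqref{eq:k=1}. Let $k\ge2$, and put $N=n-k+1$ and
$\bfd'=(d_2,\dots,d_k)$.

\emph{Step 1: choices independent of $\bfd$.}
Apply Lemma \ref{lem:flag} to a very ample power $L_1^\kappa$. For $1\le a\le N$ the variety $Y_a$ is
smooth and geometrically connected of dimension $n-a\ge k-1$. The section $h_a|_{Y_a}$ vanishes
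transversally at $p$, so there is a point $p_a\in U\cap\bR Y_a$ with $h_a(p_a)\ne0$. The points $p_a$
are distinct, since $p_a\in Y_a\setminus Y_{a+1}$.

By ampleness, there are an integer $c$ and the following sections on $X$:
\begin{itemize}
\item sections $g_{i,a}$ of $L_i^c$, for $2\le i\le k$ and $1\le a\le N$, which vanish on $Y_{a+1}$ and
do not vanish at $p_a$;
\item sections $g_{c'}$ of $L_1^{c'}$, for $c\le c'<c+\kappa$, which vanish at none of the points $p_a$.
\end{itemize}
Choose disjoint open neighborhoods $U_a\subset U$ of the points $p_a$ on which all the $L_i$ are trivial
and the sections $h_a$, $g_{i,a}$, $g_{c'}$ have no zeros. Put $W_a=U_a\cap\bR Y_a$. Shrinking $U_a$, we
identify it with $B_a\times W_a$, where $B_a\subset\bR^a$ is a ball around the origin, the first
projection is $(h_0/h_a,\dots,h_{a-1}/h_a)$, and $W_a$ corresponds to $\{0\}\times W_a$.

\emph{Step 2: the sections $s_2,\dots,s_k$.}
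We apply the induction hypothesis to $Y_a$, the open set $W_a$, the bundles $L_2,\dots,L_k$ and the
degrees $d_i-c$. It gives sections $s_{i,a}$ of $L_i^{d_i-c}|_{Y_a}$ such that
\begin{equation}\label{eq:ind}
R\bigl((s_{2,a},\dots,s_{k,a})|_{W_a}\bigr)\succeq\Theta_{Y_a}(\bfd')-O(v_{n-a}(\bfd')/d).
\end{equation}
The shift of the degrees by $c$ is absorbed in the error term. For large $d$ the sections $s_{i,a}$
extend to $X$ by Serre vanishing, and we fix such extensions. Put
\[
s_i=\sum_{b=1}^N\eta^b\,g_{i,b}\,s_{i,b}\in H^0(X,L_i^{d_i}),\qquad 2\le i\le k .
\]
The terms with $b<a$ vanish on $Y_a$, because $Y_a\subset Y_{b+1}$. Hence $\eta^{-a}s_i|_{Y_a}$ tends to
$g_{i,a}s_{i,a}|_{Y_a}$ as $\eta\to0$. By Lemma \ref{lem:stable} we can fix $\eta>0$ such that for all $a$
the restriction of $s'=(s_2,\dots,s_k)$ to $W_a$ satisfies the estimate \eqref{eq:ind}.

\emph{Step 3: the section $s_1$.}
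Write $d_1=\kappa m+c'$ with $c\le c'<c+\kappa$. Let $F(x_0,\dots,x_N)$ be the form of degree $m$ given by
Lemma \ref{lem:form}, and put
\[
s_1=g_{c'}\,F(h_0,\veps h_1,\dots,\veps^Nh_N),\qquad \veps>0 .
\]
On $U_a=B_a\times W_a$ we rescale the first factor by setting $h_l/h_a=\veps^{a-l}u_l$ for $0\le l<a$.
Any compact subset of $\bR^a\times W_a$ lies in the rescaled chart when $\veps$ is small. In this chart
\[
\frac{s_1}{g_{c'}\,\veps^{am}h_a^m}
=F\Bigl(u_0,\dots,u_{a-1},1,\veps\frac{h_{a+1}}{h_a},\dots,\veps^{N-a}\frac{h_N}{h_a}\Bigr).
\]
So, after this normalization of $s_1$, the section $s=(s_1,s')$ converges as $\veps\to0$ to the map
\[
\bR^a\times W_a\to\bR^k,\qquad (u,w)\mapsto\bigl(F^{(a)}(u),\,s'(w)\bigr),
\]
in the $C^1$ topology on compact sets. The manifold of regular zeros of the limit is
$V(F^{(a)})\times V(s'|_{W_a})$. The sets $U_a$ are disjoint, so Lemmas \ref{lem:stable} and
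\ref{lem:rank} show that for small $\veps$
\[
R(s|_U)\succeq\sum_{a=1}^NR(F^{(a)})\,R(s'|_{W_a}).
\]

\emph{Step 4: the count.}
We have $m=d_1/\kappa+O(1)$. By Lemma \ref{lem:form}, \eqref{eq:ind} and \eqref{eq:mult},
\[
R(F^{(a)})\,R(s'|_{W_a})\succeq E_a(t)\,(d_1/\kappa)^a\,\Theta_{Y_a}(\bfd')
-O\bigl(d_1^av_{n-a}(\bfd')/d\bigr).
\]
The class of $Y_a$ is $\kappa^ac_1(L_1)^a$. Therefore
\[
\sum_{a=1}^NE_a(t)\,(d_1/\kappa)^a\,\Theta_{Y_a}(\bfd')=\Theta_X(\bfd),\qquad
\sum_{a=1}^Nd_1^av_{n-a}(\bfd')=v_n(\bfd),
\]
and the theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ci}]
For large $d$ the bundle $\bigoplus_iL_i^{d_i}$ is globally generated. Theorem \ref{thm:local} and
Corollary \ref{cor:smooth} give a smooth complete intersection $Z$ with
\[
\sum_jb_j(\bR Z)t^j\succeq\Theta_X(\bfd)-O(v_n(\bfd)/d).
\]
By \eqref{eq:ST} and Lemma \ref{lem:hodge}, the sum of the coefficients on the left is at most
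$\Theta_X(\bfd)|_{t=1}+O(v_n(\bfd)/d)$. Hence each $b_j(\bR Z)$ differs from the corresponding
coefficient of $\Theta_X(\bfd)$ by $O(v_n(\bfd)/d)$. Both claims now follow from Lemma \ref{lem:hodge},
which also shows that $v_n(\bfd)=O(b_*(\bC Z))$ for large $d$.
\end{proof}

\begin{cor}\label{cor:bundle}
Suppose that $\bR X\ne\emptyset$. Let $L$ be ample and let $\cE$ be a vector bundle of rank $k$ on $X$,
$1\le k\le n$. For all large $d$ the bundle $\cE\otimes L^d$ has a transverse section whose zero locus $Z$
satisfies
\[
b_*(\bC Z)-b_*(\bR Z)=O(d^{n-1}),\qquad b_j(\bR Z)=h^{j,n-k-j}(\bC Z)+O(d^{n-1}).
\]
\end{cor}
\begin{proof}
Choose $c$ and sections $\sigma_1,\dots,\sigma_k$ of $\cE\otimes L^c$ which form a frame over a nonempty
open set $U\subset\bR X$. Let $s_1,\dots,s_k$ be the sections of $L^{d-c}$ given by Theorem \ref{thm:local}
for this $U$. Over $U$ the section $\sum_is_i\sigma_i$ has the same regular zeros as $(s_1,\dots,s_k)$.
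Now we argue as in the proof of Theorem \ref{thm:ci}.
\end{proof}

\begin{example}
Let $n=3$ and $k=2$. Since $E_2=(1+t)/2$, we obtain curves in $X$ with
\[
\frac12\Bigl(d_1^2d_2\,(L_1^2L_2)+d_1d_2^2\,(L_1L_2^2)\Bigr)\bigl(1+O(1/d)\bigr)
\]
real components. The components counted by the first term are near the curve $Y_2$. Those counted by
the second term are near the surface $Y_1$.
\end{example}

\begin{rem}
Asymptotic maximality cannot be replaced by maximality in these statements. Complex conjugation acts
trivially on the mod $2$ cohomology of a maximal variety \cite{DK00}, and $H^i(\bC X)$ embeds into
$H^i(\bC Z)$ for $i\le n-k$. Let $X$ be the real form of $\bP^l\times\bP^l$ in which conjugation exchanges
the factors. It has real points, and conjugation acts nontrivially on $H^2(\bC X)$. So no smooth complete
intersection of ample divisors in $X$ of dimension at least two is maximal. We do not claim that our error
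term is optimal.
\end{rem}

\appendix
\section{Projective spaces}
Here we prove Proposition \ref{prop:proj}. The scheme, with one suspension and several joins in each layer
of the Newton simplex, is that of Itenberg and Viro \cite{IV07} in the recursive form due to Arnal
\cite{Ar22}. The intersection rank allows us to count the cycles without describing the patchworked
hypersurface globally.

For a polynomial $f$ with regular value zero let $\widetilde H_*(V(f))$ be the kernel of the map
$H_*(V(f))\to H_*(\mathrm{pt})$. We define $\widetilde r_j(f)$ and $\widetilde R(f)$ by restricting the
intersection pairing to this kernel. Clearly, $\widetilde r_j(f)\ge r_j(V(f))-2$.

\begin{lem}\label{lem:join}
Let $f(u)$ and $g(v)$ be polynomials on $\bR^a$ and $\bR^b$, $a,b\ge1$, with regular value zero. Then the
function $f(u)+zg(v)$ on $\bR^{a+b}\times\bR^*$ satisfies
\[
R(f+zg)\succeq t\,\widetilde R(f)\,\widetilde R(g).
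\]
\end{lem}
\begin{proof}
The manifold
\[
M=\{z_0f(u)+z_1g(v)=0\}\subset\bR^{a+b}\times\bR\bP^1
\]
is the blow-up of $\bR^{a+b}$ along $B=V(f)\times V(g)$. The normal bundle of $B$ is trivial, so the
exceptional divisor $B\times\bR\bP^1$ has a neighborhood diffeomorphic to the product of $B$ and an open
M\"obius band. It follows that the map
\[
H_j(B)\to H_{j+1}(M),\qquad\gamma\mapsto\widehat\gamma=\gamma\times[\bR\bP^1],
\]
preserves intersection numbers.

We have $V(f+zg)=M\setminus D$, where
\[
D=\{z_0z_1=0\}=\bigl(V(f)\times\bR^b\bigr)\sqcup\bigl(\bR^a\times V(g)\bigr).
\]
Each of the two parts of $D$ meets the exceptional divisor transversally in a copy of $B$. So the
intersection of $\widehat\gamma$ with $D$ consists of the images of $\gamma$ in the homology of the two parts.
Both images vanish if $\gamma\in\widetilde H_*(V(f))\otimes\widetilde H_*(V(g))$. By Lemma \ref{lem:rank}(4),
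the classes $\widehat\gamma$ for such $\gamma$ come from $M\setminus D$. This proves the inequality.
\end{proof}

\begin{lem}\label{lem:susp}
Let $f(u)$ be a polynomial on $\bR^a$, $a\ge1$, with regular value zero. Then the functions $f(u)\mp w^2$ on
$\bR^{a+1}$ satisfy
\[
R(f-w^2)+R(f+w^2)\succeq(1+t)\,\widetilde R(f).
\]
\end{lem}
\begin{proof}
We may assume that $V=V(f)$ is nonempty. Let $D_\pm=\{\pm f\ge0\}$, and let $K_j^\pm$ be the kernel of
$H_j(V)\to H_j(D_\pm)$. Since $\bR^a$ is contractible, the Mayer--Vietoris sequence gives
$\widetilde H_j(V)=K_j^+\oplus K_j^-$.

The manifold $S_\pm=\{w^2=\pm f\}$ is the double of $D_\pm$, and it contains $V$ as a two-sided hypersurface.
Hence any two classes coming from $V$ have intersection number zero in $S_\pm$. A class $\gamma\in K_j^\pm$
bounds a chain in $D_\pm$. The double of this chain is a class $\widehat\gamma\in H_{j+1}(S_\pm)$ whose
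intersection with $V$ is $\gamma$. We choose $\widehat\gamma$ to depend linearly on $\gamma$. Thus we obtain maps
\[
K^\pm_{j-1}\oplus\widetilde H_j(V)\to H_j(S_\pm),\qquad
\widetilde H_{a-j}(V)\oplus K^\pm_{a-1-j}\to H_{a-j}(S_\pm).
\]
The pullback of the intersection pairing of $S_\pm$ is block triangular. Its diagonal blocks are the
intersection pairings in $V$ on $K^\pm_{j-1}\times\widetilde H_{a-j}(V)$ and on
$\widetilde H_j(V)\times K^\pm_{a-1-j}$. Adding their ranks over both signs, we get
\[
r_j(S_+)+r_j(S_-)\ge\widetilde r_{j-1}(f)+\widetilde r_j(f).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:proj}]
For $a=1$ we take a polynomial with $m$ simple real roots. Assume that the proposition holds for $a\le N$, and
let us prove it for $a=N+1$. We may suppose that $m\ge3$.

\emph{Step 1: the layers.}
For $0\le i\le m-1$ let $F_i(x_0,\dots,x_N)$ be the form of degree $m-i$ given by Lemma \ref{lem:form}. For
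$0<\veps<1$ we put
\[
\phi_i=\begin{cases}
F_i(x_0,x_1,\dots,x_N), & i\text{ even},\\
F_i(\veps^{-N}x_N,\dots,\veps^{-1}x_1,x_0), & i\text{ odd}.
\end{cases}
\]
For $0\le a\le N$ consider the chart of $\bR\bP^N$ with coordinates $(u,v)\in\bR^a\times\bR^{N-a}$ defined by
\[
x_l=u_l\ \ (l<a),\qquad x_a=1,\qquad x_l=\veps^{l-a}v_{N-l}\ \ (l>a).
\]
In this chart, as $\veps\to0$,
\begin{equation}\label{eq:limits}
\phi_i\to F_i^{(a)}(u)\ \ (i\text{ even}),\qquad
\veps^{a(m-i)}\phi_i\to F_i^{(N-a)}(v)\ \ (i\text{ odd}).
\end{equation}
Let $Q_a\subset\bR\bP^N$ be the cube $(-\rho,\rho)^N$ in the $a$-th chart. For $a<b$ one has
$|x_b|<\veps\rho|x_a|$ on $Q_a$ and $|x_a|<\rho|x_b|$ on $Q_b$. So the cubes are disjoint if $\veps\rho^2<1$.

We choose first $\rho$ large and then $\veps$ small, and apply Lemma \ref{lem:stable} to the limits
\eqref{eq:limits}. The positive constant factors in \eqref{eq:limits} can be absorbed by rescaling the variables
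$z$ and $w$ of Lemmas \ref{lem:join} and \ref{lem:susp}. These two lemmas and \eqref{eq:mult} give the following
for all $1\le j\le m-2$.
\begin{itemize}
\item[(i)] For $1\le a\le N-1$, on $Q_a\times\bR^*$ one has
\[
R(\phi_j+z\phi_{j+1})\succeq t\,E_aE_{N-a}\,(m-j)^N-O(m^{N-1}).
\]
\item[(ii)] Let $Q=Q_N$ if $j$ is even and $Q=Q_0$ if $j$ is odd. Then $\phi_{j-1}$ and $\phi_{j+1}$ are positive
on $\overline Q$, because $F_{j\pm1}^{(0)}>0$. On $Q\times\bR$ one has
\[
R(\phi_j-w^2)+R(\phi_j+w^2)\succeq(1+t)\,E_N\,(m-j)^N-O(m^{N-1}).
\]
\end{itemize}
From now on $\rho$ and $\veps$ are fixed.

\emph{Step 2: gluing the layers.}
For $\tau>0$ consider the form of degree $m$
\[
\Phi(x_0,\dots,x_N,y)=\sum_{i=0}^{m-1}\tau^{i^2}y^i\phi_i(x).
\]
We show that each function in (i) and (ii) is a limit of $\Phi$ as $\tau\to0$, in suitable coordinates and up to a
nonvanishing factor. In this step $m$ is fixed, and the implied constants may depend on it.

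For (i) we work over $Q_a$ and substitute $y=\tau^{-2j-1}z$. Then $\Phi$ is proportional to
\[
\sum_i\tau^{(i-j)(i-j-1)}z^{i-j}\phi_i,
\]
which tends to $\phi_j+z\phi_{j+1}$ in the $C^1$ topology on compact subsets of $Q_a\times\bR^*$.

For (ii) we work over $Q$, fix $\sigma=\pm1$, and substitute $y=-\sigma\tau^{-2j}\zeta$ with $\zeta>0$. Then $\Phi$ is
proportional to
\begin{equation}\label{eq:three}
\phi_j-\sigma\tau\bigl(\zeta\phi_{j+1}+\zeta^{-1}\phi_{j-1}\bigr)
+\sum_{|l|\ge2}\tau^{l^2}(-\sigma\zeta)^l\phi_{j+l},
\end{equation}
where $\phi_i=0$ for $i\notin[0,m-1]$. We replace $\zeta$ by the coordinate
\[
w=(\tau\zeta\phi_{j+1})^{1/2}-(\tau\zeta^{-1}\phi_{j-1})^{1/2}.
\]
Over each point of $Q$ this is a diffeomorphism $\bR_{>0}\to\bR$. With $\psi=(\phi_{j-1}\phi_{j+1})^{1/4}$ we have
\begin{gather*}
\tau\bigl(\zeta\phi_{j+1}+\zeta^{-1}\phi_{j-1}\bigr)=w^2+2\tau\psi^2,\\
\log\zeta=2\operatorname{arsinh}\frac{w}{2\sqrt\tau\,\psi}+\frac12\log\frac{\phi_{j-1}}{\phi_{j+1}} .
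\end{gather*}
On a compact subset of $Q\times\bR$ the first formula gives $\zeta^{\pm1}=O(\tau^{-1})$. The second shows that the
first derivatives of $\log\zeta$ are $O(\tau^{-1/2})$. Since $l^2-|l|\ge2$, the last sum in \eqref{eq:three} is
$O(\tau^{3/2})$ in the $C^1$ norm. Hence \eqref{eq:three} tends to $\phi_j-\sigma w^2$ in the $C^1$ topology on
compact sets.

Lemma \ref{lem:stable} attaches a relatively compact open set to each of the finitely many limits. We claim that for
small $\tau$ the corresponding subsets of $\bR\bP^{N+1}$ are disjoint. Subsets lying over different cubes are disjoint.
Over $Q_a$ with $1\le a\le N-1$, the $j$-th subset has $|y|$ of order $\tau^{-2j-1}$. Over $Q_0$ and over $Q_N$, the
subset with indices $(j,\sigma)$ satisfies
\[
K^{-1}\tau^{1-2j}\le-\sigma y\le K\tau^{-1-2j}
\]
with $K$ independent of $\tau$, and only one parity of $j$ occurs over each of these two cubes. This proves the claim.

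\emph{Step 3: the count.}
For small $\tau$, Lemmas \ref{lem:stable} and \ref{lem:rank}(2) allow us to add the estimates (i) and (ii). Using
\eqref{eq:euler}, we obtain
\[
R(\Phi)\succeq(N+1)E_{N+1}\sum_{j=1}^{m-2}(m-j)^N-O(m^N)\succeq E_{N+1}\,m^{N+1}-O(m^N),
\]
where $\Phi$ is regarded as a section of $\cO(m)$ on $\bP^{N+1}$. By Corollary \ref{cor:smooth}, the Betti numbers of
some smooth hypersurface of degree $m$ satisfy the same estimate. Lemma \ref{lem:affine} now gives the required
polynomial in $N+1$ variables.
\end{proof}

\end{document}
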